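\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,linkcolor=black,citecolor=black]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sone}{\mathbb{S}^1}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Ein}{Ein}
\DeclareMathOperator{\Or}{O}
\DeclareMathOperator{\PO}{PO}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\spn}{span}

\title{On hyperconvexity and positivity for orthogonal groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

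\begin{document}

\begin{abstract}
Labourie (2006) and Guichard (2008) proved that a representation of a closed surface group into $\PGL_n(\R)$ is Hitchin exactly when it preserves a circle in projective space on which any $n$ points are independent. We prove the counterpart of this theorem for the $\Theta$-positive representations into $\PO(p,q)$ of Guichard and Wienhard, for all $2\le p\le q$. Namely, a representation is $\Theta$-positive if and only if it preserves a circle of isotropic lines on which any $2p-2$ points span a subspace of signature $(p-1,p-1)$, and any $2p-1$ points span a subspace of signature $(p,p-1)$. The circle is only assumed to be continuous, and the representation is not assumed to be Anosov. Such a description was previously available for $p=2$. Taking $q=p$, we obtain a characterization of Hitchin representations in type $D$. We also show that a light cone contains at most $2p-2$ points of a positive circle, which is optimal for every $q$.
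\end{abstract}

\maketitle

\section{Introduction}\label{sec_intro}

\noindent A circle in $\mathbb{P}(\R^n)$ is called \emph{hyperconvex} if any $n$ of its points are linearly independent. Let $\Gamma$ be the fundamental group of a closed orientable surface of genus at least two, with boundary circle $\Sone$. Labourie \cite{labourie} showed that every Hitchin representation \cite{hitchin} of $\Gamma$ into $\PGL_n(\R)$ admits an equivariant hyperconvex circle, and Guichard \cite{guichard} proved the converse. Thus these components of the representation variety can be recognized from one curve, using only linear algebra.

Guichard and Wienhard \cite{gw18,gw25} placed Hitchin representations in the larger class of \emph{$\Theta$-positive} representations. Among classical groups, this class consists of Hitchin representations, maximal representations into Hermitian groups of tube type, and a family of representations into $\PO(p,q)$. The theorem of Labourie and Guichard covers Hitchin representations of types $A$, $B$, and $C$, and maximal representations are recognized by the Maslov index of triples on a circle \cite{biw}. This leaves the problem of finding such a description for type $D$ and for $\PO(p,q)$. In this paper we solve it in both cases.

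\subsection{Hyperconvexity vs.\ positivity}
Fix $2\le p\le q$, and let $V$ be a real vector space with a symmetric bilinear form of signature $(p,q)$. Let $\Ein$ denote the \emph{Einstein universe} of isotropic lines in $V$. When we say that a subspace has \emph{signature} $(a,b)$, we mean that it is nondegenerate, with $a$ positive and $b$ negative directions.

\begin{defn}\label{defn_hyperconvex}
A continuous map $\xi:\Sone\to\Ein$ is \emph{hyperconvex} if
\begin{enumerate}[label=(H\arabic*), leftmargin=40pt, itemsep=2pt]
\item\label{H1} the lines at any $2p-2$ distinct points span a subspace of signature $(p-1,p-1)$; and
\item\label{H2} the lines at any $2p-1$ distinct points span a subspace of signature $(p,p-1)$.
\end{enumerate}
\end{defn}

Positivity is a condition of a different kind. It concerns flags $F_1\subset\cdots\subset F_{p-1}$ of isotropic subspaces, and it is expressed through factorizations in a semigroup of unipotent matrices (see Definition~\ref{defn_positive}). Our main result says that for representations, the two conditions agree.

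\begin{thm}\label{main}
Let $2\le p\le q$, and let $\rho:\Gamma\to\PO(p,q)$ be a representation. Then the following are equivalent:
\begin{enumerate}[label=(\roman*), leftmargin=*, itemsep=2pt]
\item\label{main_positive} $\rho$ is $\Theta$-positive; and
\item\label{main_convex} there exists a $\rho$-equivariant hyperconvex map $\xi:\Sone\to\Ein$.
\end{enumerate}
Moreover, any such $\xi$ is the first component of a continuous, equivariant, positive map to the space of isotropic flags.
\end{thm}

Condition \ref{main_convex} involves no flags, no differentiability, and no assumption on the dynamics or the Zariski closure of $\rho$. Since $\Theta$-positive representations are discrete and faithful and form connected components of the representation variety \cite{bp,glw,bglpw}, the same now holds for representations satisfying \ref{main_convex}. In the split case we obtain the following.

\begin{cor}\label{type_D}
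Let $p\ge3$. A representation of $\Gamma$ into the identity component of $\PO(p,p)$ is Hitchin if and only if it admits an equivariant map $\Sone\to\Ein$ which is hyperconvex for the given form or for its negative.
\end{cor}

\subsection{Signatures of positive tuples}
The implication \ref{main_positive} $\Rightarrow$ \ref{main_convex} does not use the group action. It comes from a statement about finitely many flags, in which $F^0$ only serves as a base point.

\begin{thm}\label{signature}
Let $(F^0,F^1,\dots,F^m)$ be a positive tuple of isotropic flags, where $2\le m\le 2p-1$. Then the lines $F^1_1,\dots,F^m_1$ span a nondegenerate subspace of dimension $m$. Its signature is $(m/2,m/2)$ if $m$ is even, and $(p,p-1)$ if $m=2p-1$.
\end{thm}

A \emph{light cone} is the set of points of $\Ein$ orthogonal to a given isotropic line. Taking orthogonal complements in Theorem~\ref{signature}, we see that any $2p-2$ points of a positive circle lie on a light cone, while no $2p-1$ points do. This threshold does not depend on $q$.

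\subsection{History}\label{sec_history}
When $p=2$, the $\Theta$-positive representations are the maximal ones, and \ref{H1} follows from \ref{H2}. In this case Theorem~\ref{main} follows from work of Burger, Iozzi, and Wienhard \cite{biw}; see Collier, Tholozan, and Toulisse \cite{ctt} for the formulation in terms of triples of signature $(2,1)$.

For $p\ge3$, the relevant components were first detected using Higgs bundles \cite{abcggo}, and $\Theta$-positive representations were then studied in \cite{bp,glw,bglpw}. The closest earlier results concern three points at a time. Pozzetti, Sambarino, and Wienhard \cite[Theorem 10.3]{psw} showed that if $\rho$ is $\Theta$-positive, then $\wedge^k\rho$ is $(1,1,2)$-hyperconvex for $k\le p-2$, and Beyrer and Pozzetti \cite{bp_collar,bp} established related transversality and cross-ratio properties. To our knowledge, neither implication of Theorem~\ref{main} was known for $p\ge3$.

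Flamm, Tholozan, Wang, and Zhang \cite{ftwz} conjectured that in every $\Theta$-positive structure, a given flag is transverse to all but boundedly many members of a positive tuple. They verified this for the Hermitian groups and for types $A$, $B$, $C$, and $G_2$, in the latter cases using work of Saldanha, Shapiro, and Shapiro \cite{sss}. Theorem~\ref{signature} gives the optimal bound for the part of this question which concerns isotropic lines in $V$. We do not treat the other members of the flag.

Several of our tools are classical. Counting zeros after a small perturbation is the standard method in the theory of Chebyshev systems \cite{karlin_studden}. Passing from a convex curve to its osculating flags is central to \cite{labourie,guichard,fg}, and the monotonicity in Proposition~\ref{monotone} is an analogue of Labourie's property (H). The deformation in Section~\ref{sec_signature} is a form of bending, in the sense of Thurston. The main difference from the linear case is that hyperconvexity only controls the zeros of vectors of nonnegative norm, and these do not form a vector space.

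\subsection{Further directions}
We do not know whether \ref{H1} can be omitted from Theorem~\ref{main} when $p\ge3$; we use it only in Lemma~\ref{parity}. It would also be interesting to find descriptions of this kind for the exceptional groups, and to determine whether an isotropic $k$-plane is transverse to all but at most $k(2p-1-k)$ flags of a positive circle.

\subsection{Outline}
Section~\ref{sec_background} recalls the definition of positivity. Section~\ref{sec_signature} contains the proof of Theorem~\ref{signature}. In Section~\ref{sec_osculating} we attach isotropic flags to an equivariant hyperconvex circle, and in Section~\ref{sec_main} we show that they are positive, which yields Theorem~\ref{main} and Corollary~\ref{type_D}.

\section{Background}\label{sec_background}

\noindent This section fixes our conventions and states the facts about positivity which we need. We refer to \cite{lusztig,gw25} for the general theory.

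\subsection{Notation}
Throughout, we set $r:=p-1$. We call $f\in V$ \emph{positive} if $\ip ff>0$, and \emph{nonnegative} if $\ip ff\ge0$. By expanding $\ip{f+\varepsilon h}{f+\varepsilon h}$, we see that
\begin{equation}\label{make_positive}
\begin{gathered}
\text{if $f$ is nonnegative and $h$ is positive,}\\
\text{then $f+\varepsilon h$ is positive for all $\varepsilon>0$ or for all $\varepsilon<0$.}
\end{gathered}
\end{equation}
We write $\|\cdot\|$ for auxiliary Euclidean norms and their operator norms. We realize $\Gamma$ as a cocompact subgroup of $\PSL_2(\R)$ acting on $\Sone=\mathbb{P}^1(\R)$. This action is minimal, and it is cocompact on triples of distinct points.

Let $\cF$ be the space of flags $F=(F_1\subset\cdots\subset F_r)$, where $F_j$ is an isotropic subspace of dimension $j$. Two flags $E,F\in\cF$ are \emph{transverse} if $E_j\cap F_j^\perp=0$ for all $j$. The group $\Or(V)$ acts transitively on transverse pairs.

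Fix vectors $e_1,\dots,e_r,e_1^*,\dots,e_r^*$ with $\ip{e_i}{e_j^*}=\delta_{ij}$ and all other products zero. Their orthogonal complement $M$ has signature $(1,q-r)$. Let $C$ be one of the two open cones of positive vectors in $M$. Define $S,S^*\in\cF$ by
$$
S_j:=\spn(e_1,\dots,e_j)\quad\text{and}\quad S^*_j:=\spn(e^*_1,\dots,e^*_j).
$$
The stabilizer of $(S,S^*)$ in $\Or(V)$ is $L:=(\R^\times)^r\times\Or(M)$. Let $U$ be the subgroup of $\Or(V)$ which fixes $S$ and acts trivially on each $S_j/S_{j-1}$ and on $S_r^\perp/S_r$. The map $u\mapsto uS^*$ is a diffeomorphism from $U$ to the set of flags transverse to $S$.

We define a homomorphism $\pi=(\pi_1,\dots,\pi_r):U\to\R^{r-1}\times M$ by
\begin{equation}\label{defn_pi}
\begin{aligned}
ue_{j+1}&\in e_{j+1}+\pi_j(u)e_j+S_{j-1}&&\text{for $j<r$},\\
um&\in m+\ip{\pi_r(u)}{m}e_r+S_{r-1}&&\text{for $m\in M$}.
\end{aligned}
\end{equation}
Conversely, given $a\in\R^{r-1}\times M$, let $X(a)$ be the element of the Lie algebra of $U$ which acts by
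$$
e_1\mapsto0,\quad e_{j+1}\mapsto a_je_j,\quad m\mapsto\ip{a_r}{m}e_r,\quad e_r^*\mapsto-a_r,\quad e_j^*\mapsto-a_je_{j+1}^*,
$$
for $j<r$ and $m\in M$. Then $\pi(\exp X(a))=a$. Finally, let $K:=\R_{>0}^{r-1}\times C$. The closed convex cone $\overline K$ contains no line, so there is a constant $c$ such that
\begin{equation}\label{pointed}
\|a^1\|+\cdots+\|a^N\|\le c\,\|a^1+\cdots+a^N\|\quad\text{for all $N$ and all }a^1,\dots,a^N\in\overline K.
\end{equation}

\subsection{Positivity}
\begin{defn}\label{defn_positive}
Let $U^{\ge0}$ be the semigroup generated by the elements $\exp X(a)$, where $a\in\overline K$ has at most one nonzero component. Let $U^{>0}$ be its interior, which is also a semigroup. We write $u\prec u'$ if $u^{-1}u'\in U^{>0}$.

A tuple of flags $(F^0,F^1,\dots,F^m)$ is \emph{positive} if there exist $g\in\Or(V)$ and $u_1\prec\cdots\prec u_m$ in $U$ such that $gF^0=S$ and $gF^i=u_iS^*$ for $1\le i\le m$. A map $\Sone\to\cF$ is \emph{positive} if it takes cyclically ordered tuples to positive tuples. A representation $\rho:\Gamma\to\PO(p,q)$ is \emph{$\Theta$-positive} if it admits a continuous, equivariant, positive map $\Sone\to\cF$.
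\end{defn}

For $q>p$ this is the notion of Guichard and Wienhard, where $\Theta$ consists of the first $p-1$ simple roots. For $q=p$, the space $\cF$ is the complete flag variety of type $D_p$, and $U^{\ge0}$ is Lusztig's totally nonnegative semigroup. The following is the only result on positivity used in the proofs of Theorems~\ref{main} and~\ref{signature}.

\begin{thm}[{Lusztig \cite{lusztig}; Guichard and Wienhard \cite{gw25}}]\label{semigroup}
The semigroup $U^{\ge0}$ is closed, and $U^{>0}$ is connected. An element $u\in U^{\ge0}$ lies in $U^{>0}$ if and only if $uS^*$ is transverse to $S^*$.
\end{thm}

By the Lie product formula, it follows that $\exp X(a)\in U^{\ge0}$ for all $a\in\overline K$. Also, writing an element of $U^{\ge0}$ as a product of generators and applying \eqref{pointed}, we find a constant $c$ such that
\begin{equation}\label{bounded}
\pi(u)\in\overline K\quad\text{and}\quad\|u\|\le\exp(c\|\pi(u)\|)\quad\text{for all }u\in U^{\ge0}.
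\end{equation}

\begin{eg}\label{eg_moment}
Take $a\in C$ with $\ip aa=1$, and let $X:=X(1,\dots,1,a)$. Up to sign, the vectors $e_1^*,Xe_1^*,\dots,X^{2r}e_1^*$ are $e_1^*,\dots,e_r^*,a,e_r,\dots,e_1$. Hence $x(t):=\exp(tX)e_1^*$ is a moment curve in the subspace $V_0:=S_r^*\oplus\R a\oplus S_r$, which has signature $(p,p-1)$. For $j\le r$, its $j$-dimensional osculating space is $\exp(tX)S_j^*$ at $t$, and $S_j$ at $\infty$. Its osculating space of dimension $2r+1-j$ at $0$ is $V_0\cap(S_j^*)^\perp$. Osculating spaces of complementary dimensions at distinct points of a moment curve are transverse, so Theorem~\ref{semigroup} gives $\exp(tX)\in U^{>0}$ for all $t>0$.
\end{eg}

\section{Signatures of positive tuples}\label{sec_signature}

\noindent We will deduce Theorem~\ref{signature} from the following independence statement. The idea is that a linear relation would allow us to bend a positive tuple indefinitely, while keeping its two ends fixed.

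\begin{prop}\label{bending}
Let $u_1\prec\cdots\prec u_m$ with $m\ge2$, and set $x_i:=u_ie_1^*$. Let $v\neq0$ be an isotropic vector orthogonal to every $x_i$. Then $x_1,\dots,x_m$ are linearly independent modulo $v$.
\end{prop}

\begin{proof}
Let $F^i:=u_iS^*$. These flags are pairwise transverse by Theorem~\ref{semigroup}, so $\ip{x_i}{x_l}\ne0$ for $i\ne l$. The relation $\prec$ is open. Therefore, after applying an isometry close to the identity to $v$ and to all $F^i$, we may assume that $\ip v{e_1}\ne0$.

For $b\in v^\perp$, consider the Eichler transformation $T(b)\in\Or(V)$ given by
$$
T(b)y:=y+\ip yvb-\ip ybv-\tfrac12\ip bb\ip yvv.
$$
We have $T(b)T(b')=T(b+b')$ and $T(\R v)=\{1\}$. Each subspace in $F^i$ is isotropic and contains $x_i$, so $T(\R x_i)$ fixes $F^i$.

Suppose that $\sum_ic_ix_i\in\R v$. For $\tau\in\R$, define
$$
g_i(\tau):=T\big(\tau(c_1x_1+\cdots+c_ix_i)\big)\quad\text{and}\quad F^i(\tau):=g_{i-1}(\tau)F^i=g_i(\tau)F^i.
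$$
Since $g_0(\tau)=g_m(\tau)=1$, the flags $F^1(\tau)$ and $F^m(\tau)$ do not depend on $\tau$. Also, $F^i(\tau)$ and $F^{i+1}(\tau)$ are always transverse, being the images of $F^i$ and $F^{i+1}$ under $g_i(\tau)$.

Let $A$ be the set of $\tau$ for which we can write $F^i(\tau)=u_i(\tau)S^*$ with $u_1(\tau)\prec\cdots\prec u_m(\tau)$. It is open and contains $0$. We claim that it is closed. For $\tau\in A$, the increments $u_i(\tau)^{-1}u_{i+1}(\tau)$ lie in $U^{\ge0}$ and have product $u_1^{-1}u_m$. By \eqref{pointed} and \eqref{bounded}, they are bounded independently of $\tau$. Hence at any $\tau\in\overline A$ we can still write $F^i(\tau)=u_i(\tau)S^*$, with increments in $U^{\ge0}$. Consecutive flags are transverse, so these increments lie in $U^{>0}$ by Theorem~\ref{semigroup}. This proves the claim, and so $A=\R$.

In particular, the line $F^i_1(\tau)$ is never orthogonal to $e_1$. It is spanned by
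$$
g_{i-1}(\tau)x_i=x_i-\tau\beta_iv,\quad\text{where }\beta_i:=\sum_{l<i}c_l\ip{x_l}{x_i}.
$$
Since $\ip v{e_1}\ne0$, we get $\beta_i=0$ for all $i$. Taking $i=2,\dots,m$ in turn gives $c_1=\cdots=c_{m-1}=0$. Then $c_mx_m\in\R v$, and pairing with $x_1$ gives $c_m=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{signature}]
We may assume that $F^i_1$ is spanned by $x_i=u_ie_1^*$, where $u_1\prec\cdots\prec u_m$. We use induction on $m$. The case $m=2$ holds because $x_1$ and $x_2$ are isotropic and not orthogonal.

Let $m\ge3$. Suppose that the Gram matrix of $x_1,\dots,x_m$ is singular, so that some nontrivial combination $w=\sum_ic_ix_i$ is orthogonal to every $x_i$. If $w\ne0$, then $w$ is isotropic, contradicting Proposition~\ref{bending} with $v=w$. If $w=0$, then the span of the $x_i$ is spanned by $m-1\le2r$ of them. By induction this span is nondegenerate, and it contains a subspace of signature $(k,k)$ with $k=\lfloor(m-1)/2\rfloor$. It therefore has at most $r$ positive and at most $r$ negative directions. Since $q\ge p>r$, its orthogonal complement contains an isotropic vector $v\ne0$, and we again contradict Proposition~\ref{bending}.

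Thus the Gram matrix is always nonsingular. The sequences $u_1\prec\cdots\prec u_m$ are parametrized by the connected space $U\times(U^{>0})^{m-1}$, so the signature is constant, and we may compute it on the curve of Example~\ref{eg_moment}. If $m=2r+1$, then the span is $V_0$. If $m=2k\le2r$, we take $k$ points near $0$ and $k$ points near $\infty$. Then the span is close to $S_k^*\oplus S_k$, and so it has signature $(k,k)$.
\end{proof}

\section{Osculating flags}\label{sec_osculating}

\noindent In this section, $\xi:\Sone\to\Ein$ is hyperconvex and $\rho$-equivariant. Our goal is Proposition~\ref{monotone}, which says that the isotropic flags osculating $\xi$ are pairwise transverse and move monotonically.

\subsection{Zeros and sign changes}
We say that $f\in V$ \emph{vanishes} at $t\in\Sone$ if $f\perp\xi(t)$. Given $s\in\Sone$, we identify $\Sone\setminus\{s\}$ with $\R$ by an orientation-preserving M\"obius map, lift $\xi$ there to a continuous curve $x(t)\in V\setminus\{0\}$, and write $f(t):=\ip f{x(t)}$. We say that $f$ has at least $N$ \emph{sign changes} on $\Sone\setminus\{s\}$ if it takes nonzero values of alternating signs at some $N+1$ increasing points. This property survives small perturbations of $f$.

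\begin{lem}\label{zeros}
\begin{enumerate}[label=(\roman*), leftmargin=*, itemsep=2pt]
\item\label{zeros_bound} A nonzero nonnegative vector has at most $2r$ zeros.
\item\label{zeros_sign} A positive vector with $2r$ zeros changes sign at each of them.
\item\label{zeros_exist} Any $2r$ distinct points are the zeros of some positive vector.
\end{enumerate}
\end{lem}

\begin{proof}
Parts \ref{zeros_bound} and \ref{zeros_exist} follow from \ref{H2} and \ref{H1} by taking orthogonal complements. For \ref{zeros_sign}, suppose that $f$ does not change sign at its zero $t$. By \ref{H2}, the lines at the zeros of $f$ are independent, so some vector $h$ vanishes at all of them except $t$. For small $\varepsilon$ of the appropriate sign, the positive vector $f+\varepsilon h$ has two zeros near $t$ and $2r-1$ others, contradicting \ref{zeros_bound}.
\end{proof}

\begin{defn}\label{defn_osculating}
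Let $\cO\subseteq\Sone\times\cF$ be the set of pairs $(s,E)$ such that for all $1\le j\le r$:
\begin{enumerate}[label=(O\arabic*), leftmargin=40pt, itemsep=2pt]
\item\label{O1} there are $j$-element sets $\sigma_n\subset\Sone$ converging to $s$, with $\spn\xi(\sigma_n)\to E_j$; and
\item\label{O2} every vector in $E_j$ has at most $j-1$ sign changes on $\Sone\setminus\{s\}$.
\end{enumerate}
\end{defn}

Note that \ref{O1} forces $E_1=\xi(s)$. It also lets us extend \ref{O2} by one step.

\begin{lem}\label{top}
If $(s,E)\in\Sone\times\cF$ satisfies \ref{O1}, then every nonnegative $f\in E_r^\perp$ has at most $r$ sign changes on $\Sone\setminus\{s\}$.
\end{lem}

\begin{proof}
Suppose that $f$ has $r+1$ sign changes. Since $E_r^\perp$ contains a positive vector, we may assume by \eqref{make_positive} that $f$ is positive. By \ref{O1}, it is a limit of vectors which vanish at $r$ points tending to $s$. Eventually these vectors are positive and have $2r+1$ zeros, contradicting Lemma~\ref{zeros}\ref{zeros_bound}.
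\end{proof}

\subsection{Existence}
The flags in Definition~\ref{defn_osculating} are required to be isotropic. We use the group action to produce them.

\begin{prop}\label{existence}
The set $\cO$ is compact and $\Gamma$-invariant, and it projects onto $\Sone$.
\end{prop}

\begin{proof}
Invariance is clear. Condition \ref{O1} is closed by a diagonal argument, and \ref{O2} is closed because sign changes survive perturbation. Since $\Gamma$ acts minimally on $\Sone$, it remains to show that $\cO\ne\emptyset$.

Take $\gamma\in\Gamma\setminus\{1\}$, with attracting fixed point $s$. Let $J$ be one of the two open arcs between the fixed points of $\gamma$, and let $t_0\in J$. Choose the lift $g\in\Or(V)$ of $\rho(\gamma)$ for which $gx(t)$ is a positive multiple of $x(\gamma t)$ on $J$, and set $x:=x(t_0)$. By Lemma~\ref{zeros}\ref{zeros_bound},
\begin{equation}\label{eventually}
\text{if $f\ne0$ is nonnegative, then $\ip f{g^nx}$ has a constant nonzero sign for $n\gg0$.}
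\end{equation}

Let $N$ be a maximal $g$-invariant negative definite subspace, and let $Z:=N^\perp$. Then $Z$ is nondegenerate with $p$ positive directions, and it has no nonzero invariant negative definite subspace. Suppose that $g|_Z$ has an eigenvalue $\lambda\notin\R_{>0}$. For $f$ in a corresponding invariant line or plane, $\ip f{g^nx}$ has the form $\operatorname{Re}(c\lambda^{-n})$. By \eqref{eventually}, this line or plane is negative definite, which is impossible. Similarly, the vectors of $Z$ orthogonal to all $g^nx$ form an invariant negative definite subspace, which must be zero. Hence $g|_Z$ has positive eigenvalues, and the component of $x$ in $Z$ is a cyclic vector.

Let $\lambda_1\ge\cdots\ge\lambda_d$ be the eigenvalues of $g|_Z$ with multiplicity, so that $\lambda_i\lambda_{d+1-i}=1$. By cyclicity, there is a unique invariant subspace $Z_j\subseteq Z$ with eigenvalues $\lambda_1,\dots,\lambda_j$, and $Z_{j-1}\subset Z_j$. Comparing eigenvalues gives $Z\cap Z_j^\perp=Z_{d-j}$. Thus $Z_{\lfloor d/2\rfloor}$ is isotropic, whence $p\le\lceil d/2\rceil$, that is, $d\ge2r+1$. It follows that $E:=(Z_1,\dots,Z_r)$ lies in $\cF$, and that $\lambda_{r+1}\ge1$. We show that $(s,E)\in\cO$.

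\ref{O1} Let $j\le r$, and let $k+1$ be the multiplicity of $\lambda_j$ among $\lambda_j,\dots,\lambda_d$. By cyclicity, the component of $g^nx$ in $Z/Z_{j-1}$ is asymptotic to $\lambda_j^nn^k$ times a nonzero vector of $Z_j/Z_{j-1}$. We have $\lambda_j\ge\lambda_{j+1}\ge1$, so $\lambda_j^nn^k\to\infty$, whereas the component of $g^nx$ in $N$ is bounded. Therefore $E_{j-1}+\xi(\gamma^nt_0)\to E_j$. Now \ref{O1} follows by induction on $j$ and a diagonal argument.

\ref{O2} No eigenvector in $Z$ is orthogonal to $x$, since it would then be orthogonal to all $g^nx$. So for $1\le j\le d$ and $f\in Z_j\setminus Z_{j-1}$, the number $\ip f{g^nx}=\ip{g^{-n}f}x$ is asymptotic to a nonzero multiple of $\lambda_j^{-n}n^{k_j}$, where $k_j:=|\{i<j:\lambda_i=\lambda_j\}|$. Consequently,
\begin{equation}\label{growth}
|h(\gamma^nt_0)/f(\gamma^nt_0)|\to\infty\quad\text{for all $f\in Z_j\setminus\{0\}$ and $h\in Z\setminus Z_j$.}
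\end{equation}
Suppose that such an $f$ has $l$ sign changes on $\Sone\setminus\{s\}$. Choose $\varepsilon>0$ so small that both vectors $f\pm\varepsilon h$ have the same signs as $f$ at $l+1$ points of alternation. For large $n$, the point $\gamma^nt_0$ lies beyond all of these points, and $\varepsilon|h|>|f|$ there by \eqref{growth}. So one of $f\pm\varepsilon h$ has $l+1$ sign changes.

For $j=r$, we take $h$ to be a positive vector of $Z\cap E_r^\perp$, and Lemma~\ref{top} gives $l\le r-1$. For $j<r$, we take $h\in E_{j+1}\setminus E_j$, and obtain $l\le j-1$ by descending induction on $j$.
\end{proof}

\subsection{Transversality and monotonicity}
The next lemma replaces the arguments about limits of osculating spaces that one would use for a smooth curve. It is proved by computing a parity in two ways.

\begin{lem}\label{parity}
Let $(s,E),(t,F)\in\cO$ with $s\ne t$, and let $1\le j,k\le r$. If $(E_j+F_k)^\perp$ contains a positive vector, then $E_j\cap F_k=0$.
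\end{lem}

\begin{proof}
Suppose otherwise. Decreasing $j$ and $k$ preserves the hypothesis, so we may assume that $j+k$ is minimal with $E_j\cap F_k\ne0$. Then
$$
W:=E_j+F_k=E_j\oplus F_{k-1}=E_{j-1}\oplus F_k.
$$
Let $\sigma^i_n\to s$ and $\tau^i_n\to t$ be $i$-element sets as in \ref{O1} for $E_i$ and $F_i$, which are empty if $i=0$. Fix a set $R\subset\Sone\setminus\{s,t\}$ of $2r-j-k+1$ points.

By Lemma~\ref{zeros}\ref{zeros_exist}, there is a positive vector $f_n$ with $\|f_n\|=1$ whose zero set is $\sigma_n^j\cup\tau_n^{k-1}\cup R$. Passing to a subsequence, $f_n$ converges to a nonnegative vector $f\in W^\perp\setminus\{0\}$, which has finitely many zeros. Surround $s$, $t$, and the points of $R$ by disjoint closed arcs whose endpoints are not zeros of $f$. By Lemma~\ref{zeros}\ref{zeros_sign} applied to $f_n$:
\begin{itemize}[itemsep=2pt]
\item $f$ has opposite signs at the two ends of each arc around a point of $R$; and
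\item the product of the signs of $f$ at the two ends of the arc around $t$ is $(-1)^{k-1}$.
\end{itemize}
By \eqref{make_positive}, we can perturb $f$ inside $W^\perp$ so that it becomes positive and keeps these signs.

Since $W=E_{j-1}\oplus F_k$, the span of $\xi(\sigma_n^{j-1}\cup\tau_n^k)$ converges to $W$. Hence there are vectors $f_n'\to f$ vanishing on $\sigma_n^{j-1}\cup\tau_n^k$. For large $n$, the vector $f_n'$ is positive and has the same signs as $f$ at the ends of our arcs. It thus has a zero in each arc around a point of $R$, which brings its number of zeros to $2r$. By Lemma~\ref{zeros}, it has no other zeros, and it changes sign at each of them. So the product of its signs at the ends of the arc around $t$ is $(-1)^k$, a contradiction.
\end{proof}

For the rest of this section, we fix $(s,E)\in\cO$ and set $I:=\Sone\setminus\{s\}$. After applying an isometry to $\xi$ and conjugating $\rho$, we may assume that $E=S$. Given $m\in\overline C\setminus\{0\}$, we set $e_{r+1}:=m$ and
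$$
Y_j:=\spn(e_1,\dots,e_j)\quad\text{for }0\le j\le r+1.
$$
All vectors in $Y_{r+1}$ are nonnegative, so the nonzero ones have finitely many zeros. In particular, a vector of $Y_{r+1}$ is determined by its values on any arc. By \ref{O2} and Lemma~\ref{top}, the vectors in $Y_j$ have at most $j-1$ sign changes on $I$. We also note that if $m\in C$, then $M\cap m^\perp$ is negative definite, and so
\begin{equation}\label{radical}
\text{every isotropic vector orthogonal to $Y_{r+1}$ lies in $E_r$.}
\end{equation}

\begin{lem}\label{chebyshev}
For $1\le j\le r+1$, every nonzero vector in $Y_j$ has at most $j-1$ zeros in $I$.
\end{lem}

\begin{proof}
First we show that $e_1$ does not vanish at any $t\in I$; here we may assume that $m\in C$. By Proposition~\ref{existence} and Lemma~\ref{parity} with $k=1$, the line $\xi(t)$ is not contained in $E_r$. By \eqref{radical}, there is a least $i\le r+1$ with $e_i(t)\ne0$. Suppose that $i>1$. Choose $i-1$ points to the right of $t$ at which evaluation on $Y_{i-1}$ is bijective, and let $f\in Y_{i-1}$ alternate in sign at them. We have $f(t)=0$. If $f$ changes sign at $t$, then it has $i-1$ sign changes, which is too many for $Y_{i-1}$. If not, then for some small $\varepsilon$ the vector $f+\varepsilon e_i$ has $i$ sign changes, which is too many for $Y_i$. Thus $i=1$.

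Now let $f\in Y_j$ be nonzero, with $a$ zeros in $I$ where it changes sign and $b$ zeros where it does not. For small $\varepsilon$ of one of the two signs, adding $\varepsilon e_1$ turns at least half of the latter zeros into pairs of sign changes. Hence $a+b\le j-1$.
\end{proof}

By Lemma~\ref{chebyshev}, for each subset $\sigma\subset I$ of size $j\le r$, there is a unique vector
$$
h_\sigma\in e_{j+1}+Y_j
$$
vanishing on $\sigma$, and it has no other zeros in $I$. It changes sign at each point of $\sigma$: otherwise, adding a small vector of $Y_j$ which vanishes at the other $j-1$ points would produce $j+1$ zeros. It depends continuously on $\sigma$ and $m$, so by connectedness, its sign to the left of $\sigma$ depends only on $j$. After applying a suitable element $(\pm1,\dots,\pm1,\pm\mathrm{id}_M)\in L$ to $\xi$, we may assume that
\begin{equation}\label{sign_rule}
h_\sigma(t)\text{ has the same sign as }\textstyle\prod_{z\in\sigma}(z-t),\quad\text{for all $\sigma$, $m$, and $t\in I$.}
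\end{equation}
For $j\ge1$, let $a(\sigma)$ denote the coefficient of $e_j$ in $h_\sigma$.

\begin{lem}\label{interpolation}
Let $1\le j\le r$, and fix $m\in\overline C\setminus\{0\}$.
\begin{enumerate}[label=(\roman*), leftmargin=*, itemsep=2pt]
\item\label{interpolation_monotone} If $|\sigma|=|\sigma'|=j$ and $\sigma$ lies entirely to the left of $\sigma'$, then $a(\sigma)<a(\sigma')$.
\item\label{interpolation_bounded} The vectors $h_\sigma$ are bounded as $\sigma$ ranges over the $j$-element subsets of a compact arc in $I$.
\end{enumerate}
\end{lem}

\begin{proof}
First let $\sigma=\kappa\cup\{z\}$ and $\sigma'=\kappa\cup\{z'\}$, where $z<z'$ and $|\kappa|=j-1$. The difference $h_{\sigma'}-h_\sigma$ lies in $Y_j$ and vanishes on $\kappa$, so
$$
h_{\sigma'}-h_\sigma=(a(\sigma')-a(\sigma))\,h_\kappa.
$$
Evaluating at $z$ and using \eqref{sign_rule}, we get $a(\sigma)<a(\sigma')$. It follows that $0<h_\sigma<h_{\sigma'}$ to the left of $\sigma$. Exchanging one point at a time, we obtain both inequalities whenever $\sigma$ lies entirely to the left of $\sigma'$. This proves \ref{interpolation_monotone}. For \ref{interpolation_bounded}, fix $\sigma'$ to the right of the given arc. Then the $h_\sigma$ are uniformly bounded on a fixed compact arc to its left, and hence are bounded in $Y_{j+1}$.
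\end{proof}

\begin{prop}\label{monotone}
With the normalizations above, let $(t,F)\in\cO$ with $t\in I$. Then $F$ is transverse to $E=S$, so that $F=uS^*$ for a unique $u\in U$. Moreover, if $(t',u'S^*)\in\cO$ with $t<t'$ in $I$, then $\pi(u')-\pi(u)\in K$.
\end{prop}

\begin{proof}
Take $m\in C$. For $1\le j\le r$, let $\sigma_n^j\to t$ be as in \ref{O1} for $F_j$. By Lemma~\ref{interpolation}\ref{interpolation_bounded}, a subsequence of $h_{\sigma_n^j}$ converges to a vector $h_j\in(e_{j+1}+Y_j)\cap F_j^\perp$. The vector $h_r$ is positive and orthogonal to $E_r+F_r$, so $E_r\cap F_r=0$ by Lemma~\ref{parity}. By \eqref{radical}, we get $F_r\cap Y_{r+1}^\perp=0$. Therefore $Y_{r+1}\cap F_j^\perp$ has dimension $r+1-j$, and so it is spanned by $h_j,\dots,h_r$. This span meets $Y_j=E_j$ trivially, which proves transversality.

Now let $m\in\overline C\setminus\{0\}$ be arbitrary. By transversality, $ue_{j+1}$ is the only vector in $e_{j+1}+Y_j$ orthogonal to $F_j$. Hence $h_{\sigma_n^j}\to ue_{j+1}$. By \eqref{defn_pi}, the numbers $a(\sigma_n^j)$ converge to $\pi_j(u)$ if $j<r$, and to $\ip{\pi_r(u)}m$ if $j=r$. The same holds for $u'$. Fix two $j$-element sets strictly between $t$ and $t'$, one to the left of the other. Comparing with them using Lemma~\ref{interpolation}\ref{interpolation_monotone}, we obtain
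$$
\pi_j(u')-\pi_j(u)>0\ \text{ for $j<r$},\quad\text{and}\quad\ip{\pi_r(u')-\pi_r(u)}m>0.
$$
The last inequality holds for all $m\in\overline C\setminus\{0\}$, so $\pi_r(u')-\pi_r(u)\in C$.
\end{proof}

\section{Hyperconvexity vs.\ positivity}\label{sec_main}

\noindent Proposition~\ref{monotone} controls only the image of each flag under $\pi$. We now use the cocompactness of $\Gamma$ to show that this is enough. In the next two lemmas, $\xi$ and $\cO$ are as in Section~\ref{sec_osculating}.

Given three elements $(s,E),(t,F),(t',F')\in\cO$ over distinct points, we can find $g\in\Or(V)$ and $u\in U$ with $g(E,F,F')=(S,S^*,uS^*)$. We call $u$ a \emph{normal form} of the triple. It is unique up to conjugation by $L$, and it does not change under the action of $\Gamma$.

\begin{lem}\label{quadratic}
There is a constant $c$ such that every normal form $u$ with $\|\pi(u)\|\le1$ satisfies
$$
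\|u-\exp X(\pi(u))\|\le c\,\|\pi(u)\|^2.
$$
\end{lem}

\begin{proof}
The triples in question form a compact set modulo $\Gamma$, and $g$ can be chosen locally continuously. Hence there is a compact set $Q$ of normal forms such that every normal form is $u=\ell u_0\ell^{-1}$, for some $u_0\in Q$ and $\ell=(\ell_1,\dots,\ell_r,R)\in L$. By Proposition~\ref{monotone}, the numbers $\pi_j(u_0)$ for $j<r$ are nonzero, and the vector $\pi_r(u_0)$ is positive.

Here $\ell e_i=\ell_ie_i$ and $\ell|_M=R$. Set $b_j:=\ell_j/\ell_{j+1}$ for $j<r$, and $b_r:=\ell_r$. Then
$$
\pi_j(u)=b_j\pi_j(u_0)\ \text{ for $j<r$},\quad\text{and}\quad\pi_r(u)=b_rR\,\pi_r(u_0).
$$
For $y$ in a compact set of positive vectors of $M$, we have $1\le\|R\|=O(\|Ry\|)$ uniformly in $R\in\Or(M)$. Indeed, this is clear for boosts, and $\Or(M)$ is the product of a compact group, a one-parameter group of boosts, and a compact group. Therefore
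\begin{equation}\label{b_bound}
|b_1|,\ \dots,\ |b_r|,\ |b_r|\,\|R\|=O(\|\pi(u)\|).
\end{equation}

An element of the Lie algebra of $U$ is determined by its components of the following three kinds, on which conjugation by $\ell$ acts as shown:
\begin{itemize}[itemsep=2pt]
\item $\R e_k\to\R e_i$ with $i<k\le r$, by the scalar $b_i\cdots b_{k-1}$;
\item $M\to\R e_i$, regarded as a vector of $M$, by $b_i\cdots b_rR$; and
\item $\R e_k^*\to\R e_i$ with $i<k\le r$, by the scalar $(b_i\cdots b_r)(b_k\cdots b_r)$.
\end{itemize}
The components of $\log u$ which involve exactly one factor $b_j$ make up $X(\pi(u))$. All others involve at least two, so they are $O(\|\pi(u)\|^2)$ by \eqref{b_bound}. Exponentiating gives the result.
\end{proof}

\begin{lem}\label{continuity}
The set $\cO$ is the graph of a continuous map $\Sone\to\cF$.
\end{lem}

\begin{proof}
Fix $(s,E)\in\cO$, normalized as in Proposition~\ref{monotone}, and identify $I=\Sone\setminus\{s\}$ with $\R$. For each $t\in I$, choose any $u(t)\in U$ with $(t,u(t)S^*)\in\cO$, and set $w(t):=\pi(u(t))$. Fix $t$, and for $\varepsilon>0$ define
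$$
y_\varepsilon:=w(t-\varepsilon)-w(t-2\varepsilon)\quad\text{and}\quad y'_\varepsilon:=w(t+\varepsilon)-w(t-2\varepsilon).
$$
Both lie in $K$. Since $w$ is increasing with respect to $K$, it has a left limit at $t$, and so $y_\varepsilon\to0$ as $\varepsilon\to0$.

Let $c_\varepsilon$ be the least real number with $c_\varepsilon y_\varepsilon-y_\varepsilon'\in\overline K$. We claim that $c_\varepsilon$ is bounded. Indeed, the four elements of $\cO$ lying over $(s,t-2\varepsilon,t-\varepsilon,t+\varepsilon)$ determine the pair $(y_\varepsilon,y'_\varepsilon)$ up to the action of $L$. The translates of $K$ under $L$ are equal or disjoint, and we may define $c_\varepsilon$ using the one which contains $y_\varepsilon$. In this way it is a continuous $\Gamma$-invariant function of the four elements. Their base points have a cross-ratio independent of $\varepsilon$, so they stay in a compact set modulo $\Gamma$. This proves the claim.

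By \eqref{pointed}, it follows that $y_\varepsilon'\to0$, and then that $w(t)-w(t-2\varepsilon)\to0$. The element $u(t-2\varepsilon)^{-1}u(t)$ is a normal form, so it tends to the identity by Lemma~\ref{quadratic}. Thus $u(t)=\lim_{\varepsilon\to0}u(t-2\varepsilon)$, whichever choice we made for $u(t)$. Since $s$ and $t$ were arbitrary, $\cO$ has exactly one element over each point of $\Sone$. As $\cO$ is compact, it is the graph of a continuous map.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
\ref{main_positive} $\Rightarrow$ \ref{main_convex}: Let $\xi$ be the first component of a continuous equivariant positive map. Given at most $2p-1$ points of $\Sone$, we choose one more point to serve as the base point, and apply Theorem~\ref{signature}.

\ref{main_convex} $\Rightarrow$ \ref{main_positive}: By Proposition~\ref{existence} and Lemma~\ref{continuity}, $\cO$ is the graph of a continuous equivariant map $F:\Sone\to\cF$ whose first component is $\xi$. We show that $F$ is positive. Fix $s\in\Sone$, normalize as in Proposition~\ref{monotone} so that $F(s)=S$, and write $F(t)=u(t)S^*$ for $t\ne s$. It suffices to prove that $u(t)\prec u(t')$ whenever $t<t'$ in $\Sone\setminus\{s\}$.

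Take a subdivision $t=t_0<t_1<\cdots<t_N=t'$, and set
$$
v_i:=u(t_{i-1})^{-1}u(t_i)\quad\text{and}\quad y_i:=\pi(v_i)\in K.
$$
The sum of the $y_i$ does not depend on the subdivision, so $\sum_i\|y_i\|$ is uniformly bounded by \eqref{pointed}. By continuity, $\max_i\|y_i\|$ tends to $0$ with the mesh. Each $v_i$ is a normal form. So by Lemma~\ref{quadratic}, for fine subdivisions both $\|v_i\|$ and $\|\exp X(y_i)\|$ are at most $\exp(O(\|y_i\|))$, and a telescoping sum gives
$$
\big\|v_1\cdots v_N-\exp X(y_1)\cdots\exp X(y_N)\big\|=O\Big(\sum_i\|y_i\|^2\Big)\longrightarrow0.
$$
The first product equals $u(t)^{-1}u(t')$, and the second lies in the closed set $U^{\ge0}$. Hence $u(t)^{-1}u(t')\in U^{\ge0}$. The flags $F(t)$ and $F(t')$ are transverse by Proposition~\ref{monotone}, so $u(t)\prec u(t')$ by Theorem~\ref{semigroup}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{type_D}]
By Fock and Goncharov \cite[Theorem 1.15]{fg}, a representation into a split adjoint group is Hitchin if and only if it admits a continuous equivariant map to the complete flag variety which is positive in their sense. In type $D_p$, their positive tuples are those which are positive in the sense of Definition~\ref{defn_positive} for the given form or for its negative. (The second possibility arises because the adjoint group contains similitudes which reverse the sign of the form.) So Theorem~\ref{main} shows that a representation with an equivariant hyperconvex map is Hitchin.

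Conversely, let $\xi$ be the first component of the boundary map of a Hitchin representation. By Theorem~\ref{signature}, it satisfies \ref{H1}, and any $2p-1$ of its points span a subspace of signature $(p,p-1)$ or $(p-1,p)$. This signature is constant, because the $(2p-1)$-element subsets of $\Sone$ form a connected space. Hence $\xi$ is hyperconvex for one of the two forms.
\end{proof}

\begin{thebibliography}{ABCGGO19}

\bibitem[ABCGGO19]{abcggo} M. Aparicio-Arroyo, S. Bradlow, B. Collier, O. Garc\'ia-Prada, P. Gothen, and A. Oliveira. $\mathrm{SO}(p,q)$-Higgs bundles and higher Teichm\"uller components. \emph{Invent. Math.} 218 (2019).

\bibitem[BGLPW]{bglpw} J. Beyrer, O. Guichard, F. Labourie, B. Pozzetti, and A. Wienhard. Positivity, cross-ratios and the collar lemma. Preprint, 2024.

\bibitem[BPa]{bp_collar} J. Beyrer and B. Pozzetti. A collar lemma for partially hyperconvex surface group representations. arXiv:2004.03559.

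\bibitem[BPb]{bp} J. Beyrer and B. Pozzetti. Positive surface group representations in $\mathrm{PO}(p,q)$. arXiv:2106.14725.

\bibitem[BIW10]{biw} M. Burger, A. Iozzi, and A. Wienhard. Surface group representations with maximal Toledo invariant. \emph{Ann. of Math.} 172 (2010).

\bibitem[CTT19]{ctt} B. Collier, N. Tholozan, and J. Toulisse. The geometry of maximal representations of surface groups into $\mathrm{SO}_0(2,n)$. \emph{Duke Math. J.} 168 (2019).

\bibitem[FTWZ]{ftwz} X. Flamm, N. Tholozan, T. Wang, and T. Zhang. Positive representations over real closed fields. arXiv:2601.05102.

\bibitem[FG06]{fg} V. Fock and A. Goncharov. Moduli spaces of local systems and higher Teichm\"uller theory. \emph{Publ. Math. Inst. Hautes \'Etudes Sci.} 103 (2006).

\bibitem[Gui08]{guichard} O. Guichard. Composantes de Hitchin et repr\'esentations hyperconvexes de groupes de surface. \emph{J. Differential Geom.} 80 (2008).

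\bibitem[GLW]{glw} O. Guichard, F. Labourie, and A. Wienhard. Positivity and representations of surface groups. arXiv:2106.14584.

\bibitem[GW18]{gw18} O. Guichard and A. Wienhard. Positivity and higher Teichm\"uller theory. arXiv:1802.02833.

\bibitem[GW25]{gw25} O. Guichard and A. Wienhard. Generalizing Lusztig's total positivity. \emph{Invent. Math.} 239 (2025).

\bibitem[Hit92]{hitchin} N. Hitchin. Lie groups and Teichm\"uller space. \emph{Topology} 31 (1992).

\bibitem[KS66]{karlin_studden} S. Karlin and W. Studden. \emph{Tchebycheff systems: with applications in analysis and statistics}. Interscience, 1966.

\bibitem[Lab06]{labourie} F. Labourie. Anosov flows, surface groups and curves in projective space. \emph{Invent. Math.} 165 (2006).

\bibitem[Lus94]{lusztig} G. Lusztig. Total positivity in reductive groups. In \emph{Lie theory and geometry}, Progr. Math. 123, Birkh\"auser, 1994.

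\bibitem[PSW]{psw} B. Pozzetti, A. Sambarino, and A. Wienhard. Anosov representations with Lipschitz limit set. arXiv:1910.06627.

\bibitem[SSS]{sss} N. Saldanha, B. Shapiro, and M. Shapiro. Finiteness of rank for Grassmann convexity. arXiv:2110.07389.

\end{thebibliography}

\end{document}
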